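# Global well-posedness at critical regularity for nonradial defocusing wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge4$, and for an explicit interval of energy-subcritical powers, we prove that the defocusing wave equation is globally well-posed for all data in the scaling-critical Sobolev space. No symmetry, smallness or a priori bound is assumed. The main new tool is an interaction Morawetz estimate on null hyperplanes. It also shows that the scattering norm of the energy-critical equation is polynomially bounded in the energy when $d\ge4$.

## 1. Introduction

We study real-valued solutions on $\mathbb R^{1+d}$ of
$$\Box u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad \Box=\partial_t^2-\Delta .\tag{1}$$
The scaling symmetry preserves the norm of $(u,u_t)$ in
$$\dot{\mathcal H}^s=\dot H^s\times\dot H^{s-1},\qquad s=\frac d2-\frac2{p-1}.$$
For $\frac12<s<1$ the equation is locally well-posed in this space [LS], but no known conserved quantity controls the norm. It is conjectured that all solutions are global and scatter. The best previous results for large data are the following.

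* **Radial data.** Dodson proved the conjecture for $d=3$ [D2] and for $d\ge4$ [D3]. Xu [X] recently proved radial global well-posedness outside a ball.
* **Conditional results.** For $d=3$, Dodson, Lawrie, Mendelson and Murphy [DLMM] proved it without symmetry, assuming that the critical norm stays bounded.
* **Unconditional nonradial results.** These require more than critical Sobolev regularity. See [KPV, GP, R] for $d=3$, [MZ] for higher dimensions, and [D3, §1] for data in $L^1$-based Besov spaces.

To my knowledge, global existence for all data in $\dot{\mathcal H}^s$ was not known for any $(d,p)$ with $\frac12<s<1$.

**Theorem 1.** *Let $d\ge4$ and $1-\frac{d+3}{2d(d-1)}<s<1$. Equivalently, let*
$$p_0:=1+\frac{4d(d-1)}{(d-1)^3+4}<p<\frac{d+2}{d-2}.$$
*Then every solution of (1) with data in $\dot{\mathcal H}^s$ is global. Moreover, for each dyadic $N>0$, the high-frequency part $P_{>N}u$ belongs to $L^{(d+1)(p-1)/2}(\mathbb R^{1+d})$ and scatters in $\dot{\mathcal H}^s$.*

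For $d=4$ the range is $\frac{17}{24}<s<1$, that is, $\frac{79}{31}<p<3$.

The second result concerns the energy-critical case. For $d=3$, Tao [T] bounded the scattering norm by $C(1+E)^{CE^{105/2}}$, where $E$ is the energy. He reports that Nakanishi's argument [N], which covers higher dimensions, also gives exponential bounds. He tentatively conjectured a polynomial bound, which was known for radial solutions [GSV].

**Theorem 2.** *Let $d\ge4$ and $p=\frac{d+2}{d-2}$. Every solution of (1) with energy $E<\infty$ satisfies*
$$\|u\|_{L^{2(d+1)/(d-2)}(\mathbb R^{1+d})}\le C_d(1+E)^{C_d}.$$

Neither theorem covers $d=3$. Theorem 1 settles the global existence half of the conjecture in the stated range. It leaves open smaller $s$ and the scattering of the lowest frequencies.

**Method.** We use the scheme of Dodson's paper [D1] on the radial cubic equation. There, almost conservation of a frequency-truncated energy (the I-method of [CKSTT1]), an almost Morawetz estimate, and long-time Strichartz estimates based on a weighted $L^2$ bound are closed in one bootstrap. No constant depends on the length of the time interval. We replace the two ingredients that use radial symmetry.

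1. In place of the Morawetz estimate in hyperbolic coordinates, we use an interaction Morawetz estimate in null coordinates. Integrated along parallel light rays, the conservation laws of (1) take the form of those of a Schrödinger equation in $d-1$ variables. This Galilean structure is familiar in light-front physics [S]. When $d-1\ge3$, the argument of [CKSTT2] can be adapted to it.
2. In place of local energy decay near the origin, we use an $L^2$ estimate weighted by the solution itself. It needs only the energy flux through light cones. Related uses of the flux appear in [T, B].

Su and Zhao [SZ] recently removed radial symmetry from Dodson's analogous argument for the cubic Schrödinger equation, above critical regularity, using a different interaction identity.

## 2. Notation and quoted results

Throughout, $d\ge4$ and $\frac12<s\le1$. Implicit constants depend only on $d$, $p$ and fixed auxiliary parameters, and never on the time interval. Write
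$$\partial=(\partial_t,\nabla),\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad E(u)=\int\tfrac12|\partial u|^2+F(u)\,dx.$$
For $h\in\mathbb R^d$ put $g^h(t,x)=g(t,x-h)$ and $D_hg=g^h-g$. For functions of $(t,x)$, $\|\cdot\|_n$ is the space-time $L^n$ norm.

The letters $K,M,N$ denote dyadic numbers. The multiplier $P_{\le K}$ has a smooth radial symbol equal to $1$ on $|\xi|\le K$ and supported in $|\xi|\le2K$. We put $P_K=P_{\le K}-P_{\le K/2}$, $u_K=P_Ku$ and $u_{\le K}=P_{\le K}u$. Set
$$q=\frac{2(d+1)}{d-1},\qquad r=\frac{(d+1)(p-1)}2.$$
Then $p<q<p+1<r$ and $\frac1{q'}=\frac{p-1}r+\frac1q$.

We use Littlewood–Paley theory, Hardy's inequality and the following standard results.

**(F1) Local theory** ([LS]; see also [D3, §§1–2]). Data in $\dot{\mathcal H}^s$ have a unique maximal solution such that $(u,u_t)$ is continuous in $\dot{\mathcal H}^s$, and $u\in L^r$ and $|\nabla|^{s-1/2}u\in L^q$ on compact time intervals. If the forward lifespan $T_+$ is finite, then $\|u\|_{L^r([0,T_+)\times\mathbb R^d)}=\infty$. The fractional chain rule gives
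$$\||\nabla|^{s-1/2}f(u)\|_{q'}\lesssim\|u\|_r^{p-1}\||\nabla|^{s-1/2}u\|_q.\tag{2}$$

**(F2) Strichartz estimates** [KT]. If $2\le m,n<\infty$, $\frac2m+\frac{d-1}n\le\frac{d-1}2$ and $\frac1m+\frac dn=\frac d2-\zeta$, then
$$\|\phi\|_{L^m_tL^n_x}+\|(\phi,\phi_t)\|_{L^\infty_t\dot{\mathcal H}^\zeta}\lesssim\|(\phi,\phi_t)(0)\|_{\dot{\mathcal H}^\zeta}+\||\nabla|^{\zeta-1/2}\Box\phi\|_{q'}.$$

**(F3) Stationary phase.** For $\chi\in C_c^\infty(\mathbb R^d\setminus\{0\})$, the multiplier $U(t)$ with symbol $e^{\pm it|\xi|}\chi(\xi/K)$ has kernel
$$O\big(K^d\langle Kt\rangle^{-(d-1)/2}\langle K(|t|-|x|)\rangle^{-2}\big).$$

**(F4) Christ–Kiselev lemma** [CK]. An integral operator bounded from $L^m_t$ to $L^n_t$ with $m<n$, acting on Banach-valued functions, remains bounded when its kernel is restricted to $t'<t$.

**(F5) Energy-critical theory** [SS, BCLPZ]. For $s=1$, solutions are global and conserve energy. They depend continuously on the data in $L^r$ on compact time intervals.

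## 3. An interaction Morawetz estimate

Let $u$ be a solution on $I=[0,T]$, and put
$$v=P_{\le1}u,\qquad G=f(v)-P_{\le1}f(u),\qquad\text{so that}\qquad \Box v+f(v)=G.$$
Sobolev embedding gives $u\in C_tL^{p_*}$, where $p_*=\frac{d(p-1)}2\in[p,p+1]$. By Bernstein's inequality, $v\in C_t(L^{p_*}\cap L^\infty)$, $G\in C_tL^2$, and $\partial v\in C^1_tH^k$ for all $k$. The differential identities below therefore hold classically.

Call a measurable function $\Phi:I\times\mathbb R^d\to[0,1]$ a *Hardy weight* if $\|\Phi(t)g\|_{L^2}\le\|\nabla g\|_{L^2}$ for all $t\in I$ and $g\in\dot H^1$. Define
$$\mathcal A=\sup_{\Phi}\int_I\!\int(|\partial v|+\Phi|v|)\,|G|\,dx\,dt,\qquad \mathcal E=E(v(0))+\mathcal A,$$
with the supremum over Hardy weights. The inner integral is at most $2\|\partial v(t)\|_{L^2}\|G(t)\|_{L^2}$. Hence $\mathcal A$ is finite and continuous in $T$.

**Lemma 3 (flux).** *For every 1-Lipschitz function $\tau:\mathbb R^d\to\mathbb R$,*
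$$\int_{\{\tau(x)\in I\}}\Big(\tfrac12|\nabla v+v_t\nabla\tau|^2+\tfrac12(1-|\nabla\tau|^2)v_t^2+F(v)\Big)\Big|_{t=\tau(x)}dx\le\mathcal E.$$
*In particular, $E(v(t))\le\mathcal E$ on $I$.*

*Proof.* The integrand is nonnegative, so we may truncate $\tau$ to take values in $I$. Integrate
$$\partial_t\big(\tfrac12|\partial v|^2+F(v)\big)-\nabla\cdot(v_t\nabla v)=v_tG$$
over $\{0<t<\tau(x)\}$. ∎

Write $x=(x_1,y)$ with $y\in\mathbb R^{d-1}$. Let $L=\partial_t+\partial_{x_1}$ and $\underline L=\partial_t-\partial_{x_1}$. Define the integral along light rays and the corresponding boundary term by
$$\overline g(\sigma,y)=\int_0^Tg(t,t-\sigma,y)\,dt,\qquad [g](\sigma,y)=g(T,T-\sigma,y)-g(0,-\sigma,y).$$
With $i,k$ indexing the $y$ variables, and repeated indices summed, set
$$\rho=\overline{(Lv)^2},\quad j_k=-\overline{Lv\,\partial_kv},\quad S_{ik}=\overline{\partial_iv\,\partial_kv},\quad m=\overline{v^2},\quad V=\overline{|v|^{p+1}}.$$
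Lemma 3 with $\tau=x_1+\sigma$ gives
$$\sup_\sigma\int(\rho+|j|+|S|+V)\,dy\lesssim\mathcal E.\tag{3}$$

**Proposition 4.** *We have*
$$\iiint\frac{V(\sigma,y)\rho(\sigma,y')}{1+|y-y'|}\,dy\,dy'\,d\sigma\lesssim\mathcal E^2.\tag{4}$$
*Also, for all $R\ge1$ and $h\in\mathbb R^d$,*
$$\iint_{\substack{t,t'\in I,\ |t-t'|\le R\\ |x-x'|\le R}}|v^h(t,x)|^2\,|\partial v(t',x')|^2\,dx\,dt\,dx'\,dt'\lesssim R^4\mathcal E^2.\tag{5}$$

*Proof.* **Conservation laws.** Let $\mathcal L=\frac12v_t^2-\frac12|\nabla v|^2-F(v)$. For any constant vector field $X$,
$$\partial_t(v_tXv)-\nabla\cdot(Xv\,\nabla v)-X\mathcal L=G\,Xv.$$
Take $X=L$ and $X=-\partial_k$, and use $\overline{\partial_{x_1}g}=-\partial_\sigma\overline g$ and $\overline{Lg}=[g]$. This gives
$$\begin{aligned}\partial_\sigma\rho+\partial_kj_k&=e_0:=\overline{G\,Lv}+[\mathcal L-v_tLv],\\ \partial_\sigma j_k+\partial_iS_{ik}+\partial_k\overline{\mathcal L}&=e_k:=-\overline{G\,\partial_kv}+[v_t\partial_kv].\end{aligned}\tag{6}$$
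The errors $e_0$ and $e_k$ have $L^1_{\sigma,y}$ norm $O(\mathcal E)$.

The equation also gives $\mathcal L=\frac14\Box(v^2)+c_p|v|^{p+1}-\frac12vG$, where $c_p=\frac12-\frac1{p+1}>0$. Since $\Box=L\underline L-\Delta_y$,
$$\overline{\mathcal L}=-\tfrac14\Delta_ym+c_pV+e_*,\qquad e_*=\tfrac12[v\underline Lv]-\tfrac12\overline{vG}.\tag{7}$$
Finally, Cauchy–Schwarz gives
$$(j\cdot\xi)^2\le\rho\,S_{ik}\xi_i\xi_k\qquad(\xi\in\mathbb R^{d-1}).\tag{8}$$

Let $\mu$ be a compactly supported probability measure on $\mathbb R^d$. Compute each density and each error for the translate $v^z$, and average against $d\mu(z)$. Relations (3) and (6)–(8) hold for these averages. Up to and including (9), the symbols denote the averaged quantities.

**The interaction functional.** Put $n=d-1\ge3$ and $\omega(y)=(R^2+|y|^2)^{1/2}$ on $\mathbb R^n$. This function is even and convex, $|\nabla\omega|\le1$, and
$$\Delta\omega=\frac{n-1}\omega+\frac{R^2}{\omega^3},\qquad-\Delta^2\omega=\frac{(n-1)(n-3)}{\omega^3}+\frac{6(n-3)R^2}{\omega^5}+\frac{15R^4}{\omega^7}>0.$$
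Define
$$\mathcal M(\sigma)=\iint\nabla\omega(y-y')\cdot j(\sigma,y)\,\rho(\sigma,y')\,dy\,dy'.$$
By (3), $|\mathcal M|\lesssim\mathcal E^2$. By (6) and (7), with $\omega$ evaluated at $y-y'$,
$$\begin{aligned}\mathcal M'={}&\iint\partial_i\partial_k\omega\,\big(S_{ik}(y)\rho(y')-j_k(y)j_i(y')\big)\\&+\iint\big(c_p\Delta\omega\,V(y)-\tfrac14\Delta^2\omega\,m(y)\big)\rho(y')\\&+\iint\partial_k\omega\,\big(e_k(y)\rho(y')+j_k(y)e_0(y')\big)+\int e_*\Psi\,dy,\end{aligned}$$
where $\Psi=\Delta\omega*_y\rho$.

To justify the integrations by parts, cut off $\nabla\omega$ at $|y-y'|\sim\Lambda$, integrate over a bounded $\sigma$-interval, and let $\Lambda\to\infty$. The cutoff errors vanish by (3), by the bound on $e_*\Psi$ below, and by Hardy's inequality in $\mathbb R^n$, which gives $\int m(y)|y-y'|^{-2}dy\lesssim\int S_{kk}\,dy\lesssim\mathcal E$.

The first line of $\mathcal M'$ is nonnegative. To see this, symmetrize in $(y,y')$ and diagonalize $\nabla^2\omega\ge0$. For each eigenvector $\xi$, (8) gives
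$$\big(S_{ik}(y)\rho(y')+S_{ik}(y')\rho(y)\big)\xi_i\xi_k\ge2\,(j(y)\cdot\xi)(j(y')\cdot\xi).$$

By (3), the terms containing $e_0$ and $e_k$ have $L^1_\sigma$ norm $O(\mathcal E^2)$. For the last term, (3) gives $\Psi\lesssim\mathcal E$. Minkowski's and Hardy's inequalities give $\|\Psi g\|_{L^2_y}\lesssim\mathcal E\|\nabla_yg\|_{L^2_y}$. Thus $\Psi(t-x_1,y)$ and all its spatial translates are $C\mathcal E$ times Hardy weights. Consequently
$$\iint|e_*|\Psi\,dy\,d\sigma\lesssim\mathcal E\big(\|\partial v\|_{L^\infty_tL^2_x}^2+\mathcal A\big)\lesssim\mathcal E^2.$$
Integrating $\mathcal M'$ now yields
$$\iiint\Big(\frac{V(\sigma,y)}{R+|y-y'|}+\frac{\mathbf 1_{|y-y'|\le R}}{R^3}\,m(\sigma,y)\Big)\rho(\sigma,y')\,dy\,dy'\,d\sigma\lesssim\mathcal E^2.\tag{9}$$

**Conclusion.** Taking $\mu=\delta_0$ and $R=1$ gives (4). For (5), let $\mu_0$ be the uniform probability measure on the segment $\{(z_1,0):|z_1|\le2R\}$. Take $\mu$ to be the average of $\mu_0$ and its translate by $h$. In terms of the original, unaveraged function $v$, (9) implies
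$$R^{-4}\iint_{|\sigma-\sigma'|\le2R,\ |y-y'|\le R}\overline{(v^h)^2}(\sigma,y)\ \overline{(Lv)^2}(\sigma',y')\lesssim\mathcal E^2.$$
This gives (5) with $Lv$ in place of $\partial v$. The same argument applies to each field $\partial_t\pm\partial_{x_l}$, $1\le l\le d$. Summing over these fields proves (5). ∎

## 4. A weighted linear estimate

Fix $\frac2{d+1}<\theta<1$ and put $\alpha=\frac{d\theta-1}2$. Let $\widetilde P_K=P_{K/2}+P_K+P_{2K}$, and define
$$\mathcal D_KH=\partial\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}\widetilde P_KH(t')\,dt'.$$

**Lemma 5.** *Let $\Omega\ge0$ be a bounded Borel function vanishing outside $I\times\mathbb R^d$, such that*
$$\int\Omega(t_0\pm|x-x_0|,x)\,dx\le1\quad\text{for all }(t_0,x_0).\tag{10}$$
*Suppose $\Box\phi=0$ and $|H|\le g_1+\Omega^{\theta/2}g_2$. Then $\psi=\partial\phi_K+\mathcal D_KH$ satisfies*
$$\|\psi\|_{L^\infty_tL^2_x}+K^{-1/2}\|\psi\|_q+K^{-\alpha}\|\Omega^{\theta/2}\psi\|_2\lesssim\|\partial\phi_K(0)\|_{L^2}+K^{1/2}\|g_1\|_{q'}+K^\alpha\|g_2\|_2.$$

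*Proof.* All the operators involved are finite combinations of operators $U(t)$ as in (F3). Consider $g\mapsto\int U(t-t')g(t')\,dt'$, with or without the restriction $t'<t$. For $l\ge0$, let $U_l$ be the part where $2^l\le1+K|t-t'|<2^{l+1}$.

Plancherel's theorem and Young's inequality give $\|U_l\|_{L^2\to L^2}\lesssim2^lK^{-1}$.

Let $k_l$ be the space-time kernel of $U_l$. Substitute $t'=t\pm|x-x'|+\varsigma$, and apply (F3) and (10) for each $\varsigma$. This gives
$$\sup_{t,x}\iint|k_l(t-t',x-x')|\,\Omega(t',x')\,dx'dt'\lesssim K^d2^{-l(d-1)/2}\int\langle K\varsigma\rangle^{-2}d\varsigma\lesssim K^{d-1}2^{-l(d-1)/2}.$$
The transposed kernel obeys the same bound. By Schur's test with test function $\Omega^{1/2}$, so does $\|\Omega^{1/2}U_l\Omega^{1/2}\|_{L^2\to L^2}$. Stein interpolation for the family $\Omega^{z/2}U_l\Omega^{z/2}$ gives
$$\|\Omega^{\theta/2}U_l\Omega^{\theta/2}\|_{L^2\to L^2}\lesssim K^{2\alpha}\,2^{l(1-\theta(d+1)/2)}.$$
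This is summable in $l$.

The version restricted to $t'<t$ is the weighted-to-weighted Duhamel estimate. By $TT^*$, the unrestricted version gives $\|\Omega^{\theta/2}U(t)g\|_2\lesssim K^\alpha\|g\|_{L^2}$. By (F2), we also have $\|U(t)g\|_q\lesssim K^{1/2}\|g\|_{L^2}$. The remaining estimates follow by composing these bounds with their duals and applying (F4), since $q'<2<q$. ∎

## 5. Proof of Theorem 1

### Exponents

Assume $p_0<p<\frac{d+2}{d-2}$. Set
$$a=\frac{\theta(p+1)}2,\qquad b=p-1-a,\qquad\gamma=1-2\alpha=2-d\theta,\qquad\delta=(d-1)p-(d+3).$$
At $\theta=\frac2{d+1}$ we have
$$\gamma=\frac2{d+1},\qquad b-a=\frac\delta{d+1},\qquad1-b=\frac{2d+3-dp}{d+1}.$$
At $p=p_0$ we have
$$\delta=\frac{4(d-3)(d+1)}{(d-1)^3+4}>\frac2{d+1},\qquad2d+3-dp=\frac{(d-3)^2(d+1)^2}{(d-1)^3+4}.$$
So $2\gamma(1-b)=(d-3)(b-a)$ at these two endpoint values. The left side decreases in $p$ and the right side increases. Since $p>p_0$, we may fix $\theta$ slightly larger than $\frac2{d+1}$ so that
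$$0<\gamma<\min(\delta,p-1,1),\qquad a<b,\qquad2\gamma(1-b)<(d-3)(b-a).\tag{11}$$
In particular, $0<\alpha<\frac12$.

### Norms

Keep the notation of Section 3, and put $w=u-v$. Let $\mathcal W$ be the set of weights $W=\mu*_x|v|$, where $\mu$ is any probability measure on $\mathbb R^d$. This set is convex and invariant under spatial translations. It contains $|v|$ and $W_h:=\frac12(|v|+|v^h|)$. On $I\times\mathbb R^d$ define
$$\|g\|_{(\beta)}=\sup_{W\in\mathcal W}\|W^\beta g\|_2,\qquad\|g\|_{X_K}=\|g\|_{L^\infty_tL^2_x}+K^{-1/2}\|g\|_q+K^{-\alpha}\|g\|_{(a)}.$$
These seminorms are translation invariant, so spatial convolution with an $L^1$ kernel is bounded on them. In any of them, and in Lebesgue norms,
$$\|g_K\|\lesssim K^{-1}\|\nabla g_K\|,\qquad\|D_hg\|\le|h|\,\|\nabla g\|.\tag{12}$$
Put
$$x_K=\|\partial u_K\|_{X_K},\qquad Y=\|\partial v\|_{(b)},\qquad Z=\Big(\sum_{K>1}K^{2s-2}x_K^2\Big)^{1/2}.$$

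**Proposition 6.** *Let $\eta>0$ be sufficiently small, depending on $d$ and $p$. Suppose that*
$$E(v(0))+\sum_{K>1}K^{2s-2}\|\partial u_K(0)\|_{L^2}^2\le\eta^2.\tag{13}$$
*Then on every interval $I=[0,T]$ in the lifespan we have $Y+Z\lesssim\eta$ and*
$$\mathcal A\le\eta^2,\qquad\|w\|_q+\|w\|_r\le\eta^{1/2}.\tag{14}$$

*Proof.* The quantities in (14) are continuous in $T$ and vanish at $T=0$. It suffices to assume (14) and improve it. Below, $c>0$ denotes a constant depending on $d$ and $p$, and
$$B=\eta+Y+Z.$$

By (13) and (14), $\mathcal E\le2\eta^2$. Use Lemma 3 together with Sobolev's, Bernstein's and Jensen's inequalities. For every $W\in\mathcal W$ we obtain
$$W\le C_0\eta,\qquad\|W\|_{L^\infty_tL^{2d/(d-2)}_x}\lesssim\eta,\qquad\|W\|_{L^\infty_tL^{p+1}_x}\le1,$$
and $\Omega=W^{p+1}$ satisfies (10). Note that $\Omega^{\theta/2}=W^a$. Applying Lemma 5 to the average of two weights gives
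$$x_K\lesssim\|\partial u_K(0)\|_{L^2}+\|\mathcal D_KP_Kf(u)\|_{X_K},$$
and, whenever $|H|\le g_1+W^ag_2$ with $W\in\mathcal W$,
$$\|\mathcal D_KH\|_{X_K}\lesssim K^{1/2}\|g_1\|_{q'}+K^\alpha\|g_2\|_2.\tag{15}$$

The quantity $Y$ is finite because $T<\infty$. The quantity $Z$ is finite by (15) with $g_1=|P_Kf(u)|$, together with (2) and the Littlewood–Paley inequality in $L^{q'}$.

**Step 1: bounds for $w$.** Bernstein's inequality and interpolation give
$$\|\partial u_K\|_n\lesssim K^{d/2-(d+1)/n}x_K\qquad(q\le n\le\infty).\tag{16}$$
In particular $\|u_K\|_r\lesssim K^{s-1}x_K$. For $K>1$ we also have $\|u_K\|_q+\|u_K\|_{(a)}\lesssim K^{-1/2}x_K$. Sum in $K$, using $s>\frac12$ and the Littlewood–Paley inequality in $L^r$. Since $q<p+1<r$, this gives
$$\|w\|_q+\|w\|_{p+1}+\|w\|_r+\|w\|_{(a)}\lesssim Z.\tag{17}$$

**Step 2: frequencies $K\le1$.** Write $f(u)=f(v)+H$. Then
$$|\nabla f(v)|\lesssim|v|^a\cdot|v|^b|\nabla v|,\qquad|H|\lesssim|w|^p+|v|^a\cdot|v|^b|w|.\tag{18}$$
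Here $\||v|^b\nabla v\|_2\le Y$ and $\||v|^bw\|_2\lesssim Z$. Also $\||w|^p\|_{q'}\le\|w\|_r^{p-1}\|w\|_q\lesssim Z$. Hence (12), (13) and (15) give
$$x_K\lesssim\eta+K^{\alpha-1}Y+Z\lesssim K^{\alpha-1}B,\qquad\|\partial u_K\|_{(a)}\lesssim K^{-\gamma}B.\tag{19}$$
Define $r_1\in(q,\infty)$ by $\frac1{r_1}=1-\frac pq$. By (16) and (19), $\|\partial u_K\|_{r_1}\lesssim K^{(\delta-\gamma)/2}B$. Since $\delta>\gamma$,
$$\|\partial v\|_{r_1}\lesssim B.\tag{20}$$

**Step 3: frequencies $K>1$.** The kernel $k_K$ of $P_K$ has integral zero, so $P_Kf(u)=\int k_K(h)D_hf(u)\,dh$. Moreover,
$$|D_hf(u)|\lesssim\big(W_h^{p-1}+|w|^{p-1}+|w^h|^{p-1}\big)\big(|D_hv|+|D_hw|\big).$$
By (12), (15) and Hölder's inequality,
$$\begin{aligned}\|\mathcal D_KD_hf(u)\|_{X_K}\lesssim{}&K^\alpha\big(|h|Y+\eta^{b-a}\|D_hw\|_{(a)}\big)\\&+K^{1/2}\big(|h|\,\|w\|_q^{p-1}\|\nabla v\|_{r_1}+\|w\|_r^{p-1}\|D_hw\|_q\big).\end{aligned}$$
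By (12),
$$\|D_hw\|_{(a)}+\|D_hw\|_q\lesssim\sum_{M>1}\min(|h|,M^{-1})M^{1/2}x_M.$$
Integrate against $|k_K(h)|$, and use (14) and (20). We obtain
$$x_K\lesssim\|\partial u_K(0)\|_{L^2}+K^{-1/2}(Y+\eta^cB)+\eta^c\sum_{M>1}\min\Big(\frac KM,\frac MK\Big)^{1/2}x_M.$$
Multiply by $K^{s-1}$ and take the $\ell^2$ norm. Since $|s-1|<\frac12$, Schur's test gives
$$Z\lesssim\eta+Y+\eta^cB.\tag{21}$$

**Step 4: the Morawetz estimate controls $Y$.** We claim that for each $K\le\frac12$ there are functions $g,\tilde g\ge0$ with
$$|\partial v|\lesssim g+\tilde g,\qquad\|g\|_{(1)}\lesssim K^{(d-3)/2}\eta^2,\qquad\|\tilde g\|_{(a)}\lesssim K^{-\gamma}B.\tag{22}$$
By (19), the sum $\sum_{K<M\le1}|\partial u_M|$ may be included in $\tilde g$. It remains to treat $\partial u_{\le K}=P_{\le K}\partial v$.

If $T\le1/K$, take $g=|\partial u_{\le K}|$. Hölder's and Bernstein's inequalities give
$$\|Wg\|_2\le T^{1/2}\|W\|_{L^\infty_tL^{2d/(d-2)}_x}\|g\|_{L^\infty_tL^d_x}\lesssim K^{(d-3)/2}\eta^2.$$

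If $T>1/K$, let $I_t=I\cap[t-K^{-1},t+K^{-1}]$, which has length at least $1/K$. The fundamental theorem of calculus gives
$$|\partial u_{\le K}(t,x)|\le\int_{I_t}\big(K|\partial u_{\le K}|+|\partial_t\partial u_{\le K}|\big)(t',x)\,dt'.$$
Since $\partial_t^2u_{\le K}=\Delta u_{\le K}-P_{\le K}f(u)$, the right side is $O(g+g_*)$, where
$$g=K^{d+1}\int_{I_t}\!\int\frac{|\partial v(t',x')|}{\langle K(x-x')\rangle^{d+5}}\,dx'dt',\qquad g_*=\int_{I_t}|P_{\le K}f(u)(t',x)|\,dt'.$$
Apply Cauchy–Schwarz to $g$, use $W^2\le\int|v^h|^2d\mu(h)$, and then apply (5). This gives
$$\|Wg\|_2^2\lesssim K^{d+1}\sum_{\substack{R\ge1/K\\ \text{dyadic}}}(KR)^{-d-5}R^4\eta^4\lesssim K^{d-3}\eta^4.$$

For $g_*$, put $r_2=\frac2{1-\theta}$. Since $\|W^a(t)\|_{L^{2/\theta}}\le1$, multiplication by $W^a(t)$ has norm at most $1$ from $L^{r_2}$ to $L^2$ and from $L^2$ to $L^{r_2'}$. In particular $\|g_*\|_{(a)}\le\|g_*\|_{L^2_tL^{r_2}_x}$. We estimate the three terms in (18) by Bernstein's inequality in $x$ and Young's inequality in $t$.

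* Since $\|\nabla f(v)\|_{L^2_tL^{r_2'}_x}\lesssim Y$, the term $f(v)$ contributes $\lesssim K^{-1}\sum_{M\le K}M^{d\theta-1}Y\lesssim K^{-\gamma}Y$.
* The term $|v|^{p-1}|w|$ has $L^2_tL^{r_2'}_x$ norm $O(Z)$. It contributes $\lesssim K^{d\theta-1}Z\le Z$.
* The term $|w|^p$ has $L^{q'}$ norm $O(Z)$. It contributes $\lesssim K^{1/q'-3/2}K^{d(1/q'-1/r_2)}Z=K^{d\theta/2}Z\le Z$.

This proves (22).

By (11), we can choose $\kappa>0$ with
$$\frac{2(1-b)}{d-3}<\kappa<\frac{b-a}\gamma.$$
Fix $W\in\mathcal W$. For $l\ge0$ let $\Sigma_l=\{2^{-l-1}<W/(C_0\eta)\le2^{-l}\}$. On this set, apply (22) with $K\sim2^{-\kappa l}$:
$$\|W^b\partial v\|_{L^2(\Sigma_l)}\lesssim(2^{-l}\eta)^{b-1}\,2^{-\kappa l(d-3)/2}\eta^2+(2^{-l}\eta)^{b-a}\,2^{\kappa\gamma l}B.$$
Both terms are summable in $l$, by the choice of $\kappa$. Thus $Y\lesssim\eta^{1+b}+\eta^{b-a}B$. Combine this with (21). Since $B$ is finite and $\eta$ is small, we can absorb the terms containing $B$ and obtain
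$$B\lesssim\eta,\qquad Y\lesssim\eta^{1+c}.\tag{23}$$

**Step 5: almost conservation.** For every Hardy weight $\Phi$ and every $W\in\mathcal W$,
$$\iint(|\partial v|+\Phi|v|)\,W^{p-1}|g|\lesssim Y\|g\|_{(a)}.\tag{24}$$
Indeed, after replacing $W$ by $\frac12(W+|v|)$, we may assume $|v|\le2W$. If $W=\mu*|v|$, then
$$\|\Phi W^{b+1}\|_2\le\|\nabla(W^{b+1})\|_2\lesssim\|W^b\,(\mu*|\nabla v|)\|_2\le Y.$$
Now (24) follows from Cauchy–Schwarz.

We expand the commutator $G$ in differences, as in [CET]. Let $k$ be the kernel of $P_{\le1}$, and let $\nu=\min(p,2)$. Taylor's formula gives
$$D_hf(v)=f'(v)D_hv+O\big(W_h^{p-\nu}|D_hv|^\nu\big).$$
We also have
$$G=-\int k(h)D_hf(v)\,dh-P_{\le1}H,\qquad\int k(h)D_hv\,dh=-P_{\le1}w.$$
Together with (18), these give
$$|G|\lesssim\int|k(h)|\Big(W_h^{p-1}|w^h|+|w^h|^p+W_h^{p-\nu}|D_hv|^\nu\Big)dh.\tag{25}$$

The first term in (25) contributes $O(YZ)$ to $\mathcal A$, by (24) and (17).

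For the second term, use $\Phi|v||w^h|^p\le\Phi|v|^p|w^h|+|w^h|^{p+1}$. By (24), (17) and (20), its contribution is
$$\lesssim\|\partial v\|_{r_1}\|w\|_q^p+YZ+\|w\|_{p+1}^{p+1}\lesssim B^{p+1}+YB.$$

For the third term, telescoping gives
$$|D_hv|^\nu\lesssim\sum_{K\le1}|D_hu_K|\,\big(|D_hu_{\le K}|+|D_hu_{\le K/2}|\big)^{\nu-1}.$$
For $K\le1$, the function $D_hu_{\le K}$ is the convolution of $v$ with a kernel of $L^1$ norm $O(K|h|)$. When $K=1$, this follows from $v=P_{\le2}v$. By convexity of $\mathcal W$, there are therefore weights $W_{h,K}\in\mathcal W$ such that
$$W_h^{p-\nu}|D_hv|^\nu\lesssim\sum_{K\le1}(K|h|)^{\nu-1}W_{h,K}^{p-1}|D_hu_K|.$$
By (24), (12) and (19), the contribution is
$$\lesssim YB\int|k(h)||h|^\nu dh\,\sum_{K\le1}K^{\nu-1-\gamma}\lesssim YB,$$
since $\nu-1>\gamma$ by (11).

Thus $\mathcal A\lesssim YB+B^{p+1}\lesssim\eta^{2+c}$ by (23). Also $\|w\|_q+\|w\|_r\lesssim\eta$ by (17). For small $\eta$ this strictly improves (14), which proves the proposition. ∎

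### Conclusion of the proof

Let $u$ have arbitrary data in $\dot{\mathcal H}^s$, and consider the rescaled solution $N^{-2/(p-1)}u(t/N,x/N)$. For this solution, the quadratic terms in (13) are bounded by a constant times
$$\int\min(1,|\xi|/N)^{2-2s}\,|\xi|^{2s-2}\,|\widehat{\partial u}(0,\xi)|^2\,d\xi.$$
Because $s<1$, this tends to zero as $N\to\infty$, by dominated convergence.

The rescaled $v(0)$ therefore tends to zero in $L^{2d/(d-2)}$. It stays bounded in $L^{p_*}$, and $p_*<p+1<\frac{2d}{d-2}$. So its potential energy also tends to zero. Hence we may assume (13).

Proposition 6 shows that $w\in L^r([0,T_+)\times\mathbb R^d)$ and that $v(t)$ is uniformly bounded in $L^{p+1}\cap L^\infty\subset L^r$. If $T_+$ were finite, $u$ would belong to $L^r([0,T_+)\times\mathbb R^d)$, contradicting (F1). Thus $T_+=\infty$.

Our bounds on $Y$, $Z$ and each $x_K$ are independent of $T$, so they hold on $[0,\infty)$. By (16) and (17), $P_{>N}u\in L^r$ for every dyadic $N$.

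Steps 2 and 3 express each $P_Kf(u)$ as an absolutely convergent superposition of functions $H_1+W^aH_2$, with $H_1\in L^{q'}$ and $H_2\in L^2$ on $[0,\infty)\times\mathbb R^d$. By the dual estimates in Lemma 5 and dominated convergence, the integrals $\int_0^\infty e^{\pm it|\nabla|}P_Kf(u)\,dt$ converge in $L^2$. So each $u_K$ scatters. Since $Z<\infty$, the high-frequency tails are small in $\dot{\mathcal H}^s$ uniformly in time, and $P_{>N}u$ scatters. Time reversal completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Now $s=1$ and $r=\frac{2(d+1)}{d-2}$. Let $E\ge1$ be an upper bound for the energy.

**Removing the frequency cutoff.** We may assume that $u\in L^p_tL^{2p}_x$ on compact time intervals. For $d\le6$ this follows from (2) and (F2).

For $d\ge7$, (F5) allows us to take data in $C_c^\infty$. We have $|\Box D_hu|\lesssim(|u|+|u^h|)^{p-1}|D_hu|$. Applying (F2) with $\zeta=\frac12$ on intervals where $\|u\|_r$ is small gives $\|D_hu\|_q=O(|h|)$ locally in time. Hence $\nabla u\in L^q$ and $\nabla f(u)\in L^{q'}$ locally in time. Then (F2) with $\zeta=1$ and $\zeta=\frac32$ puts $u$ in $L^2_t(L^{2d/(d-3)}\cap L^{2d/(d-4)})$. On compact intervals this space is contained in $L^p_tL^{2p}_x$.

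It follows that $f(u_{\le N})-P_{\le N}f(u)\to0$ in $L^1_tL^2_x$ on $[-T,T]$. Apply the rescaled forms of (3) and (4) to $u_{\le N}$. The corresponding quantity $\mathcal A$ tends to zero. Let $N\to\infty$ and then $T\to\infty$, using Fatou's lemma. With $\rho$ and $V$ now defined from $u$ by integration over whole light rays, we get
$$\operatorname*{ess\,sup}_\sigma\int V\,dy\lesssim E,\qquad\iiint\frac{V(\sigma,y)\rho(\sigma,y')}{|y-y'|}\,dy\,dy'\,d\sigma\lesssim E^2.\tag{26}$$

**Counting concentration cubes.** Use the coordinates $(t,\sigma,y)$, where $\sigma=t-x_1$. For a dyadic cube $Q$ of side $\ell$, set
$$\beta_Q=\ell^{(d-2)/2}\,|Q|^{-1}\int_Q|u|.$$
We claim that, summing over dyadic cubes of all sizes,
$$\sum_Q\beta_Q^{2p+4}\lesssim E^3.\tag{27}$$

On almost every ray, the fundamental theorem of calculus applied to $|u|^{(p+3)/2}$ gives $\sup_t|u|^{p+3}\lesssim V\rho$. Let $Q=Q_t\times Q_\sigma\times Q_y$ have side $1$, and put $\beta(\sigma)=\int_{Q_t\times Q_y}|u|\,dt\,dy$. Hölder's inequality and (26) give
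$$\beta(\sigma)^{p+1}\le\int_{Q_t\times Q_y}|u|^{p+1}dt\,dy,\qquad\beta(\sigma)^{p+3}\lesssim\int_{Q_y}V\,dy\int_{Q_y}\rho\,dy\lesssim E\int_{Q_y}\rho\,dy.$$
Multiply these, integrate in $\sigma$, and rescale. For a cube of any side $\ell$ we obtain
$$\beta_Q^{2p+4}\lesssim E\int_Q|u|^{p+1}\Big(\ell^{-1}\int_{Q_y}\rho(\sigma,y')\,dy'\Big)dt\,d\sigma\,dy.$$
Since $\sum_{\ell\text{ dyadic}}\ell^{-1}\mathbf 1_{|y-y'|\lesssim\ell}\lesssim|y-y'|^{-1}$, (27) follows from (26).

**A space-time bound.** Bernstein's inequality gives $|P_1u|+|\partial_tP_1u|\lesssim E^{1/2}$. Therefore
$$|P_1u(t,x)|^2\lesssim E^{1/2}\int_t^{t+1}|P_1u(t',x)|\,dt'\lesssim E^{1/2}\sum_{Q\text{ of side }1}\langle\operatorname{dist}((t,x),Q)\rangle^{-d-2}\beta_Q.$$
Put $n=4p+8$ and $\lambda=\frac{d-2}2-\frac{d+1}n>0$. For a time interval $J$, define
$$\varepsilon(J)^n=\sum_KK^{-\lambda n}\|u_K\|_{L^n(J\times\mathbb R^d)}^n.$$
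Take the $L^{n/2}$ norm of the pointwise bound, rescale to each frequency, and sum using (27). This gives $\varepsilon(\mathbb R)^n\lesssim E^{3+n/4}$.

**Conclusion.** Let $A_1=\sup_KK^{1/2}|u_K|$ and $A_2=\sup_KK^{-\lambda}|u_K|$. With $\vartheta=(1+2\lambda)^{-1}$,
$$|u|\le\sum_K\min(K^{-1/2}A_1,K^\lambda A_2)\lesssim A_1^{1-\vartheta}A_2^\vartheta,\qquad\frac1r=\frac{1-\vartheta}q+\frac\vartheta n.$$
Let $\mathcal S(J)=\||\nabla|^{1/2}u\|_{L^q(J\times\mathbb R^d)}$. On $J\times\mathbb R^d$ we have $\|A_1\|_q\lesssim\mathcal S(J)$ and $\|A_2\|_n\le\varepsilon(J)$. Hölder's inequality, (F2) and (2) give
$$\|u\|_{L^r(J\times\mathbb R^d)}\lesssim\mathcal S(J)^{1-\vartheta}\varepsilon(J)^\vartheta,\qquad\mathcal S(J)\lesssim E^{1/2}+\|u\|_{L^r(J\times\mathbb R^d)}^{p-1}\mathcal S(J).$$
Suppose $\varepsilon(J)^\vartheta\le cE^{-(1-\vartheta)/2}$ with $c$ small. A continuity argument then gives $\mathcal S(J)\lesssim E^{1/2}$ and $\|u\|_{L^r(J\times\mathbb R^d)}\le1$. Since $\varepsilon(J)^n$ is additive in $J$, the real line splits into $O(E^{C_d})$ such intervals. Summing over them proves Theorem 2. ∎
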